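\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Lattice Yang--Mills measure at weak coupling in four and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
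We prove that Wilson's lattice Yang--Mills theory, with any compact gauge group, is deconfined at weak coupling in every dimension $d\ge5$. In each translation invariant Gibbs state, Wilson loops obey a perimeter law and the field has a stationary gauge in which it is of size $\beta^{-1/2}$. For $SU(N)$ this is the whole range of dimensions in which deconfinement is expected. In dimension four we prove that the string tension is at most $\exp(-c\beta^{1/4})$. The proofs control iterated block averages of the field by reflection positivity and by a non-linear form of Gaussian domination.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a closed subgroup of $U(N)$ and let $\beta>0$. This article concerns the lattice Yang--Mills (YM) measure on $\Z^d$, written formally as
\begin{equation}\label{eq:YM}
d\mu(U)=Z^{-1}\exp\Big(-\frac\beta2\sum_p|U(\partial p)-1|^2\Big)\,dU .
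\end{equation}
Here $U$ assigns an element of $G$ to each edge, $dU$ is the product Haar measure, $U(\partial p)$ is the holonomy around the plaquette $p$, and $|\cdot|$ is the Frobenius norm. We interpret \eqref{eq:YM} through its Gibbs states. The basic observable is the Wilson loop
\[
W(R,T)=N^{-1}\,\E\operatorname{Re}\Tr U(\partial\varrho),
\]
where $\varrho$ is an $R\times T$ rectangle. The theory is confining if $-\log W$ grows like the area of $\varrho$, and deconfined if it grows like the perimeter.

For $SU(N)$ and small $\beta$ the area law is a theorem of Osterwalder and Seiler \cite{OS78}; see \cite{CNS25} for recent progress. For large $\beta$ the perimeter law is known for finite groups \cite{Sei82} and for $U(1)$ in $d\ge4$ \cite{Gut80,FS82}. For $SU(N)$, the closest results we know are deconfinement when one direction has a period of order at most $\beta$ \cite{BS83}, and a perimeter law for $SU(2)$ under a constraint that removes vortices \cite{KT98}.

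It has been expected since \cite{Cre79} that four is the critical dimension for $SU(N)$. For $d\ge5$ and large $\beta$ the theory should be deconfined. For $d=4$ it should confine, with a string tension that is exponentially small in $\beta$. We know of no published proof of the first statement. Towards the second, reflection positivity bounds the string tension by $O(1/\beta)$ \cite{Sei78}. Ba\l aban's renormalisation group \cite{Bal89} reaches much further in scale, but its conclusions concern partition functions in finite volume.

Chevyrev \cite{Che19} showed that the two-dimensional YM field has a gauge in which it is as regular as perturbation theory predicts; see \cite{CKM26,DN26,BCHZ26} for the present state of that theory. His proof has a deterministic part, a multiscale gauge that makes sense in any dimension, and a probabilistic part that uses the exact solvability of $d=2$. He asks what can be done in higher dimensions. Our purpose is to supply probabilistic bounds for $d\ge4$, where it is the large scales that should be nearly free, and to deduce bounds on Wilson loops.

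\subsection*{Outline of results}

\begin{theorem}\label{thm:main}
Let $G$ be a closed subgroup of $U(N)$ and $d\ge4$. There exist $\beta_0,C,c>0$, depending only on $G$ and $d$, such that the following holds for all $\beta\ge\beta_0$, all translation invariant Gibbs states, and all $R,T\ge1$.
\begin{enumerate}
\item[(i)] If $d\ge5$, then $W(R,T)\ge\exp\big(-C(R+T)/\beta\big)$.
\item[(ii)] If $d=4$, then $W(R,T)\ge\exp\big(-(R+T)-e^{-c\beta^{1/4}}RT\big)$.
\end{enumerate}
\end{theorem}

The theorem covers all infinite volume limits with periodic boundary conditions. In terms of the string tension $\sigma(\beta)=\limsup_{R\to\infty}-R^{-2}\log W(R,R)$, it says that
\[
\sigma(\beta)=0\quad(d\ge5),\qquad \sigma(\beta)\le e^{-c\beta^{1/4}}\quad(d=4).
\]
Together with \cite{OS78}, part (i) shows that $SU(N)$ lattice gauge theory has a deconfinement transition in every dimension $d\ge5$. An upper bound of perimeter type is in \cite{SY82}. We also obtain a large scale counterpart of the gauge fixing theorem of \cite{Che19}.

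\begin{theorem}\label{thm:gauge}
In the setting of Theorem~\ref{thm:main}(i), there is a translation invariant random gauge field $\tilde U$ with $\E|\tilde U(e)-1|^2\le C/\beta$ for all edges $e$, whose transform by independent Haar distributed gauge variables has law $\mu$.
\end{theorem}

The proofs are completed at the end of Section~\ref{sec:prob}. Section~\ref{sec:RP} develops the consequences of reflection positivity that we need. Section~\ref{sec:det} defines a block average of gauge fields, of the type introduced in \cite{Bal85}, and proves deterministic bounds on it. Section~\ref{sec:prob} shows that the iterated averages remain nearly flat. We never compute an effective action.

For $d\ge5$ the difficulty comes from rare plaquettes of large curvature, which could assemble into large vortices of codimension two. Reflection positivity forces the correlations of every local observable to decay like $|x|^{2-d}$. Applied to the density of such plaquettes, this is too weak in dimensions five and six. We therefore use it twice. In $d$ dimensions, it shows that a functional of large loops in a two-dimensional plane changes little when the plane is displaced. In the $d-2$ transverse dimensions, it then shows that this functional self-averages. Both steps work precisely when $d\ge5$.

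For $d=4$ we use a different mechanism. After a small Gaussian noise is added to the field, Gaussian domination holds for all gauge invariant Lipschitz functions. Hence the restriction of the measure to a planar box of side $L$ is concentrated at scale $(\beta^{-1}\log L)^{1/2}$. The problem becomes two-dimensional, with concentration taking the place of exact solvability.

\begin{remark}
Part (ii) falls short of the prediction, which has $\beta$ in place of $\beta^{1/4}$. It gives no lower bound on $\sigma(\beta)$. Our constants are not uniform in $N$.
\end{remark}

\subsection*{Motivation and further directions}

Part (ii) shows that any confining continuum limit in four dimensions requires a lattice spacing smaller than every power of $1/\beta$. Part (i) shows that a proof of confinement in four dimensions must use the dimension. By \cite{Cha21}, it also shows that for $SU(N)$, $d\ge5$ and large $\beta$, centre symmetry is broken in the sense of that paper.

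It would be of interest to reach the exponent $1$ in part (ii). Our losses come from a union bound, from the logarithm in the planar concentration bound, and from the first order error in Lemma~\ref{lem:speed}.

\section{Notation and conventions}

\subsection{Gauge fields}

For matrices we write $\ip{X,Y}=\operatorname{Re}\Tr X^*Y$, $|X|^2=\ip{X,X}$ and $\Ad_gX=gXg^{-1}$. We let $\pi(X)$ be the point of $G$ nearest to $X$ when this is unique. The map $\pi$ is smooth near $G$. For points of $\mathbb R^d$, $|x|$ is the supremum norm and $B(x,r)$ is the corresponding ball.

A gauge field $V$ assigns elements of $G$ to oriented edges, with $V(y,x)=V(x,y)^{-1}$. We write $V(\gamma)$ for the holonomy along a path, $[x,y]$ for a straight path, and $\gamma^\omega(x,y)$ for the path from $x$ to $y$ that adjusts the coordinates in the order $\omega$. We omit $\omega$ for the standard order. For a loop or a rectangle we set $s(\gamma)=|V(\gamma)-1|$, which depends on neither base point nor orientation. We often use the following form of Stokes' theorem: if a loop of length $n$ lies in a box, then $s(\gamma)\le C(n,d)\sum_ps(p)$, the sum being over the plaquettes of the box.

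We put $Q(g)=e^{-\beta|g-1|^2/2}$. Gibbs states are invariant under gauge transformations. A state is \emph{periodic} if it is invariant under $P\Z^d$ for some $P\ge1$. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable. Constants $C$, and those implicit in $\lesssim$, depend only on $G$ and $d$. Constants $C_M$ may also depend on the block size $M$.

\subsection{Mirrors}

A \emph{root} is a vector $n$ of the form $\pm e_i$ or $\pm e_i\pm e_j$. Its \emph{coroot} is $n^\vee=2n/(n\cdot n)$. A \emph{mirror} is a hyperplane $\{n\cdot x=a\}$ with $a\in\Z$; it is an \emph{axis} or a \emph{diagonal} mirror according to the type of $n$. A \emph{half-mirror} is a hyperplane $\{x_i=a+\frac12\}$. When working with a half-mirror, we split each edge in direction $i$ at its midpoint $m$, writing $U(x,x')=U(x,m)U(m,x')$ with independent Haar variables $U(x,m)$.

The reflection $\theta$ in such a hyperplane acts on gauge fields. A measure is \emph{reflection positive} (RP) if it is $\theta$-invariant and $\E[F\cdot F\circ\theta]\ge0$ for all bounded real $F$ depending on one closed half-space.

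Diagonal mirrors and half-mirrors cut some plaquettes in two. A cut plaquette has weight $Q(A_pB_p^{-1})$, where $A_p,B_p$ are the holonomies along its two halves from one crossing point to the other. The reflection exchanges $A_p$ and $B_p$.

\section{Reflection positivity}\label{sec:RP}

\subsection{Gibbs states}

In finite volume, reflection positivity is classical \cite{OS78,FILS78}. However, axis and diagonal mirrors require different boundary conditions, and we need both in the same state. Chessboard estimates were extended to periodic Gibbs states in \cite{HP22}. We use the following statement.

\begin{theorem}\label{thm:RP}
Let $\beta>0$ and let $\mu$ be a periodic Gibbs state.
\begin{enumerate}
\item[(a)] $\mu$ is invariant under all symmetries of $\Z^d$, and is RP for every mirror.
\item[(b)] The two sides of an axis mirror are conditionally independent given the edges in the mirror.
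\item[(c)] For every half-mirror and every finite set $\Lambda$ of plaquettes cut by it, the measure $\prod_{p\in\Lambda}Q(A_pB_p^{-1})^{-1}\mu$ is RP.
\end{enumerate}
\end{theorem}

We first factorise the cut plaquettes. There are a probability measure $\lambda$ and a function $k$, bounded above and below by positive constants, with
\[
Q(AB^{-1})=\int k(A,\zeta)k(B,\zeta)\,\lambda(d\zeta).
\]
Indeed, $Q(AB^{-1})=e^{-\beta N}(e^{t\ip{A,B}})^{\beta/t}$, and we take $t$ small with $\beta/t$ an integer. Then $e^{t\ip{A,B}}=\E[k_0(A)k_0(B)]$, where
\[
k_0(A)=1+\sum_{\alpha\ne0}\zeta_\alpha(t^{|\alpha|}/\alpha!)^{1/2}A^\alpha\in[\tfrac12,\tfrac32].
\]
The sum is over multi-indices in the real coordinates of $A$, and the $\zeta_\alpha$ are independent signs.

Fix a mirror or half-mirror $H=\{h=0\}$, where $h(x)=n\cdot x-a$. Attach a variable $\zeta_p$ to the centre of each plaquette cut by a hyperplane $\{h=j\}$, $j\in\Z$, and replace its weight by $k(A_p,\zeta_p)k(B_p,\zeta_p)$. In this extended system the interaction is bounded, and each term lies between two consecutive hyperplanes. Its Gibbs states are obtained from those of \eqref{eq:YM} by sampling the extra variables, given $U$, by a fixed local rule.

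\begin{lemma}[Folding]\label{lem:fold}
Let $D$ be a multiple of the period $P$ of $\mu$. There is a periodic Gibbs state $\nu_D$ of the extended system that agrees with $\mu$ on $\{0\le h\le D\}$, is $\theta$-invariant, and makes the two sides of $H$ conditionally independent given the variables in $H$.
\end{lemma}

\begin{proof}
Give the slab $\{0\le h\le D\}$ its law under $\mu$, and give the other slabs $\{jD\le h\le(j+1)D\}$ the successive mirror images of this law. Glue the slabs conditionally independently along their walls. The resulting measure $\nu_D$ is periodic and has the same energy density as $\mu$. By the variational principle \cite[Thm.~15.39]{Geo11}, it is a Gibbs state provided its entropy density is at least that of $\mu$.

Group the variables into cells, indexed by the translations in $P\Z^d$ parallel to $H$ and by a translation raising $h$ by $D$, so that $\{0<h\le D\}$ is one layer of cells. The entropy $\mathsf s$ of $\mu$ per cell is the conditional entropy of a cell given its lexicographic past \cite[Prop.~15.16]{Geo11}. By the chain rule, any $r$ cells of this layer have conditional entropy at least $r\mathsf s$ given the wall $\{h=0\}$. Reversing the order, the same holds for $\{0\le h<D\}$ given $\{h=D\}$. Under $\nu_D$, each layer has one of these two conditional laws given everything below it. The chain rule over layers gives the required bound.
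\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RP}]
Let $H$ be an axis mirror, and let $\cF_I$ be generated by the edges in $\{h\in I\}$. For an edge $e\subset H$, let $P_e^\pm$ be the holonomies, starting with $e$, of the two plaquettes that contain $e$ and leave $H$. Take a finite set $\Lambda$ of such edges and $\sigma\in G^\Lambda$. Under the substitution $U(e)\mapsto\sigma_eU(e)$, every Gibbs state is quasi-invariant with density $w_0w_+w_-$, where $w_0>0$ is $\cF_{\{0\}}$-measurable and
\[
w_\pm=\prod_{e\in\Lambda}Q(\sigma_eP_e^\pm)/Q(P_e^\pm).
\]
On $\cF_{[0,D]}$ this density is $w_0w_+\E[w_-|\cF_{[0,D]}]$. As $\mu=\nu_D$ on $\cF_{[0,D]}$, we obtain
\[
\E_\mu[w_-|\cF_{[0,D]}]=\E_{\nu_D}[w_-|\cF_{[0,D]}]=\E_\mu[w_+|\cF_{\{0\}}].
\]
Every irreducible character occurs in $Q$ with a positive coefficient, because the defining representation is faithful. Hence, as $\sigma$ varies, the functions $w_\pm$ span a dense set of continuous functions of $(P_e^\pm)_{e\in\Lambda}$. Letting $D\to\infty$, we see that the law of $P^-$ given $\cF_{[0,\infty)}$ is the law of $P^+$ given $\cF_{\{0\}}$. By gauge invariance, the edges from $H$ to the next hyperplane are conditionally independent Haar variables. So the law of the layer below $H$, given everything above $H$, is the mirror image of the law of the layer above $H$, given $H$.

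This holds for every axis mirror. The layers thus form a Markov chain in which consecutive layers have mirror image laws. This proves (b), and (a) for axis mirrors. In particular, every periodic Gibbs state is invariant under $2\Z^d$.

Now let $H$ be a diagonal mirror or a half-mirror. The laws of $U$ under $\mu$ and $\nu_D$ are both $2\Z^d$-invariant, and they agree on a slab of width $D$. They therefore agree on any given finite set of edges once $D$ is large. Since $\nu_D$ is RP for $H$, so is $\mu$, with the variables $\zeta_p$ included. The reflections considered generate all symmetries of $\Z^d$, which proves (a). For (c), use that $Q(A_pB_p^{-1})^{-1}$ is the average of $k(A_p,\zeta_p)^{-1}k(B_p,\zeta_p)^{-1}$ over the conditional law of $\zeta_p$.
\end{proof}

\subsection{Decay of correlations}

The next result is a lattice form of the unitarity bound of quantum field theory. It is related to the sliding-scale infrared bound of \cite{ADC21}, which also combines axis and diagonal mirrors; see also \cite{Qiu26}. We need a version for observables of positive thickness.

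Let the symmetry group of $\Z^m$, $m\ge3$, act orthogonally on a real Hilbert space. Write $\tau_x$ for translations, $\nabla_x=\tau_x-1$, and $\theta_n$ for the reflection in $\{n\cdot x=0\}$. Let $\Pi$ be the projection onto the vectors invariant under all coroot translations.

\begin{proposition}\label{prop:decay}
Suppose $f$ is such that, for every root $n$, we have $\ip{\theta_nh,h}\ge0$ for all $h$ in the span $\mathcal H_n$ of the vectors $\tau_xwf$, where $n\cdot x\ge10$ and $w$ is a symmetry fixing $0$. Then
\[
|\ip{f,\tau_x(f-\Pi f)}|\le C(m)\,(1+|x|)^{2-m}\max_i\|\nabla_{e_i}f\|^2 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the convex hull of the vectors $\pm wf$. Normalise so that $\|\nabla_bg\|\le1$ for all $g\in\mathcal B$ and all coroots $b$. Set
\[
a(r)=\sup|\ip{\nabla_bg,\tau_x\nabla_{b'}g'}|,\qquad S(r)=\max_{j\le r}(1+j)^ma(j),
\]
where $|x|=r$, $g,g'\in\mathcal B$, and $b,b'$ are coroots. The main step is to show that $S$ is bounded.

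Fix a root $n$, and write $\theta=\theta_n$ and $T=\tau_{n^\vee}$. On $\mathcal H_n$ consider the form $(h,h')=\ip{\theta h,h'}$, with seminorm $\|\cdot\|_n$. For this form $T$ is symmetric. It is non-negative by positivity for the mirror $\{n\cdot x=-1\}$. It is a contraction, by iterating Cauchy--Schwarz, since $\|T^kh\|_n\le\|h\|$. Translations orthogonal to $n$ are isometries commuting with $T$. As $z-\theta z=(n\cdot z)n^\vee$, for large $r$ we have
\begin{equation}\label{eq:OSnorm}
\|\tau_z\nabla_bg\|_n^2\lesssim r^{-m}S(r)\qquad\text{if } r/5\le n\cdot z\le r/3 .
\end{equation}

Let $|x|=r$ be large; by symmetry suppose $x_1=r$. Each coroot is a sum of at most three vectors $\pm n^\vee$ with $n\in\{e_1,e_1\pm e_j\}$ and $n\cdot x\ge r$. To bound $a(r)$, it thus suffices to bound $I=\ip{\nabla_bg,\tau_{x'}(T-1)g'}$ when $n\cdot x'\ge r-C$. Write $x'=y+z+kn^\vee$ with $n\cdot y,\,n\cdot z\in[\frac r4,\frac r4+2]$ and $k\ge r/5$. Then
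\[
I=\big(h,(T-1)T^k\tau_zg'\big),\qquad h=\theta\tau_{-y}\nabla_bg,\qquad\|h\|_n^2\lesssim r^{-m}S(r).
\]
Choose $m-1$ mutually orthogonal coroots $b_i$ orthogonal to $n$. For small $\delta>0$, let $A$ be the average of the translations by $\sum k_ib_i$ with $0\le k_i<\delta r$. Telescoping and \eqref{eq:OSnorm} give $\|(1-A)\tau_zg'\|_n\lesssim\delta r\,(r^{-m}S(r))^{1/2}$. Since $(T-1)T^k$ has norm at most $1/k$, the contribution of $(1-A)\tau_zg'$ to $I$ is $O(\delta r^{-m}S(r))$.

For the remaining part, write $z=z_0+k'n^\vee$ with $j_0:=n\cdot z_0\in\{10,11\}$, and put $v=A\tau_{z_0}g'$. The spectral theorem gives
\[
\|(T-1)T^kA\tau_zg'\|_n^2\le k^{-1}(v,(1-T)v).
\]
The right side is the square of a seminorm of $g'$. Splitting $g'$ into its even and odd parts, which lie in $\mathcal B$, we may suppose that $\theta g'=\pm g'$. Then $(v,(1-T)v)=\pm(K(j_0)-K(j_0+1))$, where $K(j)=\ip{Ag',T^jAg'}$. Since $K(0)-K(j)=\frac12\|(T^j-1)Ag'\|^2$, it follows that
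\[
(v,(1-T)v)\lesssim\|(T-1)Ag'\|^2\lesssim(\delta r)^{1-m}\sum_{j\le r}(1+j)^{m-2}a(j).
\]
Combining the two parts, for any $r_0\geq1$ and all sufficiently large $r$,
\[
r^ma(r)\lesssim\delta S(r)+\delta^{-m}\sum_{j\le r}(1+j)^{m-2}a(j)\lesssim(\delta+\delta^{-m}r_0^{-1})S(r)+\delta^{-m}r_0^{m-1}.
\]
Taking $\delta$ small and then $r_0$ large gives $S(r)\le\frac12S(r)+C$. Hence $a(r)\lesssim(1+r)^{-m}$.

Finally let $x_1=|x|=r$. The bounded sequence $j\mapsto\ip{f,\tau_{x+2je_1}f}$ has second differences $O((1+r+j)^{-m})$. So it converges, and its first term is within $O((1+r)^{2-m})$ of the limit. The limit is $\ip{f,\tau_xf_1}$, where $f_1$ is the projection of $f$ onto the $\tau_{2e_1}$-invariant vectors. As $a(r)\to0$, we have $\nabla_bf_1=0$ for every coroot $b$. Thus $f_1=\Pi f$.
\end{proof}

\subsection{Gaussian domination for Lipschitz functions}

The following extends the inequality of Fr\"ohlich, Simon and Spencer \cite{FSS76} from linear to Lipschitz observables. A bound for Polyakov loops in the same spirit is in \cite{BS83}.

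Let $\xi$ be a family of independent centred Gaussian matrices, indexed by unoriented edges, whose real coordinates have variance $1/\beta$. Reversing an edge replaces a matrix by its adjoint. Fix a direction $i$ and let $U_t$ be the restriction of $U$ to $\{x_i=t\}\cong\Z^{d-1}$. For a function $F$ of matrices on the edges of $\Z^{d-1}$, set $\bar F(V)=\E_\xi F(V+\xi)$. Lipschitz constants refer to the Euclidean norm.

\begin{proposition}\label{prop:GD}
Let $\mu$ be a periodic Gibbs state. Let $(F_t)$ be finitely many bounded, gauge invariant Lipschitz functions, each depending on finitely many edges. Then
\[
\E\exp\sum_t\big(\bar F_t(U_t)-\bar F_t(U_{t+1})\big)\le\exp\Big(\beta^{-1}\sum_t\Lip(F_t)^2\Big).
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:RP}(b), $(U_t)$ is a stationary Markov chain. It is therefore enough to prove the operator bound
\begin{equation}\label{eq:onestep}
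\E\big[\varphi(U_0)\,e^{\bar F(U_0)-\bar F(U_1)}\,\psi(U_1)\big]\le e^{\Lip(F)^2/\beta}\|\varphi\|_2\|\psi\|_2
\end{equation}
for bounded $\varphi,\psi\ge0$. For the half-mirror $\{x_i=\frac12\}$, the fields $A=(A_p)$ and $B=(B_p)$ are gauge transforms of $U_0$ and $U_1$. Hence $\bar F(U_0)=\bar F(A)$ and $\bar F(U_1)=\bar F(B)$.

On the finitely many plaquettes involved, introduce $Z=A+B+\xi$. The conditional density of $Z_p$ is $k_{A_p}(Z_p)k_{B_p}(Z_p)/Q(A_pB_p^{-1})$, where $k_A(Z)\propto\exp(\beta\ip{A,Z}-\beta|Z|^2/4)$. By Theorem~\ref{thm:RP}(c), the joint law of $(U,Z)$ is RP, with $Z$ placed on the half-mirror. Consider
\[
J_+=e^{F(Z-B)-\bar F(B)},\qquad J_-=J_+\circ\theta=e^{F(Z-A)-\bar F(A)}.
\]
Then $J_+$ is a function of $Z$ and the upper half-space. Since $Z-B=A+\xi$, Jensen's inequality gives $\E_\xi J_+\ge e^{\bar F(A)-\bar F(B)}$. On the other hand, Gaussian concentration gives
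\[
\E_\xi[J_+J_-]=\E_\xi\,e^{F(A+\xi)-\bar F(A)+F(B+\xi)-\bar F(B)}\le e^{2\Lip(F)^2/\beta}.
\]
By reflection positivity, the left side of \eqref{eq:onestep} is at most
\[
\E[\varphi(U_0)J_+\psi(U_1)]\le\E[\varphi(U_0)\varphi(U_1)]^{1/2}\,\E[\psi(U_0)\psi(U_1)J_+J_-]^{1/2},
\]
and \eqref{eq:onestep} follows.
\end{proof}

\section{Deterministic bounds}\label{sec:det}

Fix an even integer $M\ge100d$, and let $V$ be a gauge field on $\Z^m$ with $m\in\{2,d\}$. We write $\avg_y$ for the average over the lattice point $y$ nearest to a uniform point of $[-\frac M2,\frac M2]^m$. The coordinates of $y$ are independent, symmetric, and uniform modulo $M$.

\subsection{Block averages}

A \emph{frame} at $a\in M\Z^m$ is a family $u_a(y)$ of holonomies along paths from $a$ to $a+y$, contained in $B(a,M/2)$ and of length at most $2mM$. For neighbours $a,b\in M\Z^m$, define
\[
X_{ab}(y)=u_a(y)V([a+y,b+y])u_b(y)^{-1},\qquad\cR V(a,b)=\pi(\avg_yX_{ab}(y)).
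\]
If the nearest point is not unique, we set $\cR V(a,b)=V([a,b])$. Then $\cR V$ is a gauge field on $M\Z^m$. Put $v_{ab}=\avg_y|X_{ab}(y)-\avg X_{ab}|^2$.

A \emph{flag} $\alpha=(x;e,e')$ is the loop $x,\,x+e,\,x+e+e',\,x+e',\,x$, where $e,e'$ are orthogonal unit lattice vectors. We set
\[
F_\alpha=\tfrac12\big(V(\alpha)-V(\alpha)^*\big),\qquad F^\eta_\alpha=F_\alpha1_{\{s(\alpha)\le\eta\}}.
\]
Both satisfy
\begin{equation}\label{eq:odd}
F_{(x+e;-e,e')}=-\Ad_{V(x+e,x)}F_{(x;e,e')},
\end{equation}
and likewise in $e'$.

Let $P$ be the $M\times M$ square at the origin in the $(1,2)$-plane, and let $\square=\{0,\dots,M-1\}^2$ in that plane. Define $\Sigma=\sum_{p\subset B(0,5M)}s(p)$ and
\[
\Xi=\avg_y\Ad_{u_0(y)}\big(V(\partial P+y)-1\big),\qquad\Phi^\eta=\avg_y\sum_{x\in y+\square}\Ad_{V(\gamma(0,x))}F^\eta_{(x;e_1,e_2)}.
\]

\begin{lemma}\label{lem:block}
For any frames, the following hold.
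\begin{enumerate}
\item[(a)] $|\cR V(a,b)-V([a,b])|\le C_M\sum s(p)$, the sum being over the plaquettes within distance $M$ of $[a,b]$.
\item[(b)] $|\cR V(\partial P)-1-\Xi|\lesssim\sum_{(a,b)\subset\partial P}v_{ab}$.
\item[(c)] If $s(p)\le\eta\le1$ for all $p\subset B(0,5M)$, then $|\cR V(\partial P)-1-\Phi^\eta|\le C_M\eta\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Stokes' theorem, each $X_{ab}(y)$ satisfies the bound in (a). Hence so do their average and its nearest point in $G$.

For (b), extend $\pi$ from a neighbourhood of $G$ to a smooth map on all matrices. Taylor's formula gives $\avg X_{ab}=\avg\pi(X_{ab})=\pi(\avg X_{ab})+O(v_{ab})$. Thus $\cR V(a,b)=\avg X_{ab}+O(v_{ab})$ when $v_{ab}$ is small, and this is trivial otherwise. The product of the four matrices $X_{ab}(y)$ around $P$ is $\Ad_{u_0(y)}V(\partial P+y)$. Expand each factor about its mean and average over $y$. The terms of first order vanish, and (b) follows.

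For (c), we have $v_{ab}\le C_M\Sigma^2\le C_M\eta\Sigma$. Write $V(\partial P+y)$ as a product of conjugates of plaquette holonomies, each of which is $1+F_\alpha+O(s(\alpha)^2)$. The terms of higher order are at most $C_M\eta\Sigma$. So is the effect of changing the conjugating paths.
\end{proof}

\subsection{Optimised frames}

Let $m=d$. For $z\in B(a,M/2)$ and an order $\omega$ of the axes, consider the frame $u_a(y)=V(\gamma^\omega(a,z))V(\gamma^\omega(z,a+y))$ and its cost
\[
\avg_{y,y'}\big|u_a(y)V(\gamma^\omega(a+y,a+y'))-u_a(y')\big|^2 .
\]
The \emph{optimised frame} is the one of least cost, as in the variational definition of the Landau gauge. Ties are broken by independent uniform labels, one for each triple $(a,z,\omega)$, which we regard as located at $a$. With labels included, $\cR$ commutes with all symmetries of $M\Z^d$.

For a rectangle $\varrho$ with a corner at $0$ and sides at most $2M$, set
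\[
\Lambda_\varrho=M^{-d}\sum_{x\in B(0,2M)}\big(s(\varrho+x)-\eta^2\big)_+ .
\]
The point of the next bound is that large fields enter only through planar loops, with a constant that does not depend on $M$.

\begin{proposition}\label{prop:step}
There is a convex combination $\Lambda$ of the $\Lambda_\varrho$, with coefficients independent of $V$, such that for optimised frames and $\eta\in(0,1]$,
\[
|\cR V(\partial P)-1|\le|\Phi^\eta|+C\Lambda+C_M\eta\Sigma .
\]
\end{proposition}

\begin{proof}
Consider a loop made of boundedly many axis-parallel segments, with corners in a product $\prod_iI_i$ of sets of at most four integers. It is a product of boundedly many conjugates of rectangles with corners in this product. Hence $s(\text{loop})^2\lesssim\sum s(\text{rectangle})^2$.

The optimal cost at $a$ is at most the average cost when $z=a+y''$ for an independent copy $y''$ of $y$. This is the mean of $s^2$ for a loop of the above type through $a+y$, $a+y'$ and $a+y''$. Next, $v_{ab}=\frac12\avg_{y,y'}|X_{ab}(y)-X_{ab}(y')|^2$. Up to a constant, this is bounded by the costs at $a$ and $b$ plus the mean of $s^2$ for a loop through $a+y$, $b+y$, $b+y'$ and $a+y'$.

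In each rectangle that arises, every transverse coordinate is a shifted coordinate of $y$, $y'$ or $y''$. In each of its two own directions, either the endpoints are independent such coordinates, or they are one such coordinate and its shift by $M$. All these coordinates have atoms of mass at most $1/M$, and different directions are independent. Therefore the law of the rectangle is dominated by $C$ times the law of $\varrho+x$, where $x$ is uniform in $B(0,2M)$ and $\varrho$ is independent of $x$ with a fixed law. The same is true of $P+y$. Since $s^2\le C(s-\eta^2)_++2\eta^2s$, we obtain a convex combination $\Lambda$ with
\[
\sum_{(a,b)\subset\partial P}v_{ab}\le C\Lambda+C_M\eta^2\Sigma,\qquad|\Xi|\le\eta^2+C\Lambda .
\]
If all plaquettes in $B(0,5M)$ have $s(p)\le\eta$, we apply Lemma~\ref{lem:block}(c). Otherwise $\eta^2\le\eta\Sigma$, and we apply Lemma~\ref{lem:block}(b).
\end{proof}

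\subsection{Axial frames in the plane}

Let $m=2$. The \emph{axial frame} is $u_a(y)=V(\gamma(a,a+y))$. With this choice, $\cR$ is gauge covariant and commutes with the translations and axis reflections of $M\Z^2$. The \emph{speed} of a $C^1$ family of gauge fields is the $\ell^2$ norm of its derivative.

\begin{lemma}\label{lem:speed}
Let $V^\tau$ be a $C^1$ family of gauge fields on a box in $\Z^2$, with $s(p)\le\eps\le1/C_M$ for all $p$ and $\tau$. Consider $\cR V^\tau$ on the edges at distance at least $M$ from the boundary. After a $\tau$-dependent gauge transformation, its speed is at most $1+C_M\eps$ times that of $V^\tau$.
\end{lemma}

\begin{proof}
Let $g=\cR V(a,b)$ and $\varphi_a=\avg_y\dot u_a(y)u_a(y)^{-1}$. All the $X_{ab}(y)$ are within $C_M\eps$ of $g$, and the derivative of $\pi$ at their average is within $C_M\eps$ of the orthogonal projection onto $T_gG$. Differentiating gives
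\[
\big|\dot gg^{-1}-\varphi_a+\Ad_g\varphi_b\big|\le\avg_y\sum_{e\subset[a+y,b+y]}|\dot V(e)|+C_M\eps\sum_{e\text{ near }[a,b]}|\dot V(e)|,
\]
where ``near'' means within distance $M$. The term $\varphi_a-\Ad_g\varphi_b$ is removed by the gauge transformation solving $\dot k_a=-k_a\varphi_a$. The first term on the right applies to $|\dot V|$ a non-negative matrix with row sums $M$ and column sums at most $1/M$. By the Schur test, this matrix has norm at most $1$ on $\ell^2$.
\end{proof}

\subsection{Multiscale paths}

Let $L_j=M^j$. Starting from $V_0$, we define $V_{j+1}=\cR V_j$ on $L_{j+1}\Z^m$ by rescaling, and write $s_j$ for the function $s$ of $V_j$. We use two settings.
\begin{itemize}
\item \emph{Bulk.} Here $m=d$, $V_0=U$, and the frames are optimised, with independent labels at each level.
\item \emph{Planar.} Here $m=2$, $V_0=\pi(U+\xi)$ on the $(1,2)$-plane, and the frames are axial. The nearest point is almost surely unique. We regard $\xi(e)$ as located at the midpoint of $e$.
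\end{itemize}
We call the labels and $\xi$ \emph{auxiliary variables}. The value of $V_j$ on an edge depends only on variables within distance $L_j$ of that edge. A function is \emph{supported above} a mirror if it depends only on $U$ in the closed upper half-space and on auxiliary variables in the open one. Averaging out the auxiliary variables shows that reflection positivity holds for such functions, whenever the reflection is a symmetry of the lattices involved.

A path of height $k$ is \emph{admissible at} $z$ if it is a concatenation $\gamma_0\cdots\gamma_k$, where $\gamma_j$ is a path in $L_j\Z^m\cap B(z,M^2L_j)$ with at most $M^2$ steps. Its holonomy is $V(\gamma)=V_0(\gamma_0)\cdots V_k(\gamma_k)$. Put
\[
\sigma_j(z)=\sum_{p\subset B(z,2M^2L_j)}s_j(p).
\]

\begin{lemma}\label{lem:paths}
\begin{enumerate}
\item[(a)] If $\gamma,\gamma'$ have height $k$, are admissible at $z$, and have the same endpoints, then $|V(\gamma)-V(\gamma')|\le C_M\sum_{j\le k}\sigma_j(z)$.
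\item[(b)] Let $n$ be a root, $z\in\Z^m$ and $w\in L_k\Z^m$, with $|w-z|\le20L_k$ and $n\cdot(w-z)\ge5L_k$. There is a path of height $k$ from $z$ to $w$, admissible at $z$, whose holonomy is supported above $\{n\cdot(x-z)=0\}$. It remains admissible if $z$ is moved to a neighbour and up to $100d$ steps are added at either end.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $\rho_j$ be a shortest path of level $j$ joining the starting points of $\gamma_j$ and $\gamma_j'$. Here $\rho_0$ and $\rho_{k+1}$ are trivial. Lemma~\ref{lem:block}(a) and Stokes' theorem give
\[
|V_j(\gamma_j)V_{j+1}(\rho_{j+1})-V_j(\rho_j)V_j(\gamma_j')|\le C_M\sigma_j(z),
\]
and we sum over $j$.

For (b), set $z_0=z$ and $z_{k+1}=w$. For $1\le j\le k$, choose $z_j\in L_j\Z^m$ with $|z_j-z|\le7L_j$ and $n\cdot(z_j-z)\ge5L_j$. Join $z_j$ to $z_{j+1}$ by a shortest path of level $j$, taking first the steps that increase $n\cdot x$. For $j\ge1$ this path stays in $\{n\cdot(x-z)\ge5L_j\}$, and for $j=0$ it leaves the mirror at once.
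\end{proof}

\section{Probabilistic bounds}\label{sec:prob}

By the ergodic decomposition, it suffices to prove our results for a translation invariant Gibbs state $\mu$ that is ergodic. We fix one. It is then ergodic under every subgroup $L\Z^d$. Indeed, conditioning on an $L\Z^d$-invariant event gives a periodic Gibbs state, and this is translation invariant by Theorem~\ref{thm:RP}. Ergodicity persists when the independent auxiliary variables are included. Thus, when Proposition~\ref{prop:decay} is applied in $L^2$ to the symmetries of $L\Z^d$, the projection $\Pi$ is the expectation.

The main result of this section is the following.

\begin{theorem}\label{thm:flat}
\begin{enumerate}
\item[(i)] Let $d\ge5$ and $0<\kappa<(d-4)/2$. There is $M$ such that in the bulk setting, for all large $\beta$ and all $j\ge0$,
\[
\|s_j(p)\|_2\le C\beta^{-1/2}L_j^{-\kappa}.
\]
\item[(ii)] Let $d=4$, $M=400$, and let $\delta>0$ be small enough. In the planar setting, for all large $\beta$,
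\[
\|s_j(p)\|_2\le2\delta/K\qquad\text{for all }j\le K:=\lfloor\delta^2\beta^{1/4}\rfloor .
\]
\end{enumerate}
The choice of $M$ and the thresholds for $\beta$ and $\delta$ do not depend on $\mu$.
\end{theorem}

The exponent $(d-4)/2$ is that of the free Maxwell field. Both parts start from the following bound, which is a weak form of the free energy asymptotics in \cite{Cha16}.

\begin{lemma}\label{lem:initial}
For $\beta\ge1$, we have $\E|U(\partial p)-1|^2\lesssim1/\beta$.
\end{lemma}

\begin{proof}
Let $\mathsf p(\beta)$ be the pressure. The variational principle gives $\beta\,\E|U(\partial p)-1|^2\lesssim\mathsf p(\beta/2)-\mathsf p(\beta)$. So it suffices to show that $\mathsf p(\beta)=-\frac12(d-1)\dim G\,\log\beta+O(1)$.

For the upper bound, discard the plaquettes not parallel to $e_1$ and integrate the others one at a time. For the lower bound, take a box with $n$ sites and let $v(r)$ be the Haar measure of a ball of radius $r$ in $G$. Let $\mathcal S$ be the set of fields with all edges within $r=\beta^{-1/2}$ of $1$. The action is $O(n)$ on the gauge orbit of $\mathcal S$. Two gauge transformations taking a given field into $\mathcal S$ have a ratio that changes by at most $2r$ along each edge. Such transformations therefore have measure at most $v(2r)^{n-1}$. Hence the orbit of $\mathcal S$ has measure at least $v(r)^{dn}v(2r)^{1-n}$.
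\end{proof}

\subsection{Dimensions five and higher}

Let $\eps_j=\eps_0L_j^{-\kappa}$, where $\eps_0=C\beta^{-1/2}$ is given by Lemma~\ref{lem:initial}. Suppose that $M^\kappa\ge2$ and $\eps_0\le\eta^4$, and that
\begin{equation}\label{eq:hyp}
\|s_j(p)\|_2\le\eps_j\qquad\text{for all }j\le k.
\end{equation}
We apply the notation of Section~\ref{sec:det} to $V=V_k$, and write $\eps=\eps_k$.

For $x\in L_j\Z^d$ let $b(x)=\sum_{p\ni x}\chi(s_j(p))$, where $0\le\chi(s)\le s$. Proposition~\ref{prop:decay}, applied on $L_j\Z^d$, gives
\begin{equation}\label{eq:cov}
|\operatorname{Cov}(b(x),b(x'))|\lesssim\eps_j^2\,(1+|x-x'|/L_j)^{2-d}.
\end{equation}

\begin{lemma}[Large fields]\label{lem:large}
For every $\varrho$, we have $\|\Lambda_\varrho\|_2\le(CM^{2-d/2}+C_M\eta)\,\eps$.
\end{lemma}

\begin{proof}
We use $L_k$ as the unit of length. Let $\mathbb L$ be the lattice plane containing $\varrho$. Then $\Lambda_\varrho$ is a bounded multiple of the average, over a transverse cube of radius $2M$, of the translates of
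\[
f=M^{-2}\sum_{x\in\mathbb L\cap B(0,2M)}\big(s(\varrho+x)-\eta^2\big)_+ .
\]
Note that $\E f\le C_M\eps^2/\eta^2\le C_M\eta\eps$.

Take $\chi(s)=s1_{\{s>\eta^3\}}$, so that $\E b\lesssim\eps^2/\eta^3\le\eta\eps$. Let $e$ be a unit vector orthogonal to $\mathbb L$. The loops $\partial\varrho+x$ and $\partial\varrho+x+e$ bound a band of plaquettes. Hence
\[
|s(\varrho+x+e)-s(\varrho+x)|\lesssim\sum_{x'\in\partial\varrho+x}b(x')+M\eta^3 .
\]
Each $x'$ occurs for $O(M)$ values of $x$. Moreover $f=\tau_ef=0$ unless $\Sigma>\eta^2$. Therefore
\[
|\nabla_ef|\lesssim M^{-1}\sum_{x'\in\mathbb L\cap B(0,4M)}b(x')+C_M\eta\Sigma .
\]
Since $d\ge5$, the bound \eqref{eq:cov} is summable over a plane. The last sum thus has variance $O(M^2\eps^2)$, and
\[
\|\nabla_ef\|_2\le(C+C_M\eta)\,\eps .
\]

We now apply Proposition~\ref{prop:decay} to $f$ and the symmetries of the transverse lattice, which has dimension $m=d-2\ge3$. This is allowed because $f$ depends only on variables within distance $1$ of $\mathbb L$. Here too $\Pi f=\E f$. Indeed, the same proposition, applied on a sufficiently coarse $d$-dimensional sublattice, shows that the covariances of $f$ tend to zero along that sublattice. We obtain
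\[
|\operatorname{Cov}(f,\tau_zf)|\lesssim(1+|z|)^{4-d}\max_e\|\nabla_ef\|_2^2
\]
for transverse $z$. Averaging over the transverse cube completes the proof.
\end{proof}

\begin{lemma}[Small fields]\label{lem:small}
For every $M$ there is $\eta_0>0$, independent of $k$, $\beta$ and $\mu$, such that for $\eta\le\eta_0$,
\[
\|\Phi^\eta\|_2\le CM^{2-d/2}(\log M)^{1/2}\,\eps .
\]
\end{lemma}

\begin{proof}
Fix $M$, and consider any sequence of data $(\beta,\mu,k,\eta)$ satisfying our assumptions, with $\eta\to0$. It suffices to show that $\limsup\|\Phi^\eta\|_2^2/\eps^2\lesssim M^{4-d}\log M$. For flags $\alpha,\alpha'$ of level $k$, based at $x,x'$, set
\[
\mathcal K(\alpha,\alpha')=\eps^{-2}\,\E\ip{F^\eta_\alpha,\Ad_{V_k(\gamma(x,x'))}F^\eta_{\alpha'}}.
\]
Identify $L_k\Z^d$ with $\Z^d$. Since $|\mathcal K|\le1$, we may pass to a subsequence along which $\mathcal K$ converges pointwise.

Since $|F^\eta|\le\eta$, replacing $\gamma(x,x')$ by another fixed path changes $\mathcal K$ by $O(\eta)$. The limit is therefore positive semi-definite and invariant under lattice symmetries. It is the Gram matrix of vectors $\phi_\alpha$ in a Hilbert space on which these symmetries act. By \eqref{eq:odd}, $\phi_{(x+e;-e,e')}=-\phi_{(x;e,e')}$, and likewise in $e'$.

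\emph{The limit is reflection positive.} The field $V_k$ near a mirror depends on both sides, so we cross the mirror at level $0$. We return to the original unit of length for this step. Let $n$ be a root, and take finitely many real numbers $\lambda_i$ and flags $\alpha_i$ based in $\{n\cdot x\ge10L_k\}$. Choose $w\in L_k\Z^d$ with $|w|=n\cdot w=5L_k$. Join $w$ to the base point of $\alpha_i$ by a path $\gamma_i$ of level $k$ in $\{n\cdot x\ge5L_k\}$, and put
\[
\Psi=\sum_i\lambda_i\Ad_{V_k(\gamma_i)}F^\eta_{\alpha_i}.
\]
For $z\in\Z^d\cap B(0,L_k)$ with $n\cdot z=0$, let $D_z$ be the holonomy from $z$ to $w$ given by Lemma~\ref{lem:paths}(b). Then $\Ad_{D_z}\Psi$ is supported above the mirror, so
\[
\E\ip{\Psi\circ\theta_n,\Ad_{(D_z\circ\theta_n)^{-1}D_z}\Psi}\ge0 .
\]
By Lemma~\ref{lem:paths}(a), $(D_z\circ\theta_n)^{-1}D_z$ is within $C_M\sum_{j\le k}\sigma_j(z)$ of $V_k(\gamma(\theta_nw,w))$. Let $X$ be the average of $\sum_{j\le k}\sigma_j(z)$ over the points $z$. Then
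\[
\E\ip{\Psi\circ\theta_n,\Ad_{V_k(\gamma(\theta_nw,w))}\Psi}\ge-C_M\E\big[|\Psi\circ\theta_n|\,|\Psi|\,X\big].
\]
Now $X$ is bounded by a variable $X'$, which is the sum over $j\leq k$ of $C_M$ times an average of $b(x)$, with $\chi(s)=s$, over level $j$ sites near a piece of hyperplane of size $L_k$. By \eqref{eq:hyp} and \eqref{eq:cov},
\[
\E X'\le C_M\eps_0,\qquad\|X'-\E X'\|_2\le C_M\sum_{j\le k}\eps_j(L_j/L_k)^{(d-2)/2}\le C_M\eps .
\]
Since $\|\Psi\|_2=O(\eps)$ and $|\Psi|=O(\eta)$, the error above is $O((\eps_0+\eta)\eps^2)$. In the limit we obtain $\ip{\theta_nh,h}\ge0$ for $h=\sum_i\lambda_i\phi_{\alpha_i}$.

\emph{The estimate.} Let $\psi=\sum_{a,b=\pm1}ab\,\phi_{(0;ae_1,be_2)}$. This is the sum of $\phi_{(x;e_1,e_2)}$ over the four plaquettes around $0$, and it is odd under $\theta_{e_1}$ and $\theta_{e_2}$.

Suppose $h$ is odd under $\theta_{e_i}$ and is a combination of vectors $\phi_\alpha$ based in $\{x_i=0\}$. Reflection positivity gives $\ip{h,\tau_{2te_i}h}\le0$ for $|t|\ge10$. Hence
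\begin{equation}\label{eq:type}
\Big\|\sum_{t=1}^r\tau_{2te_i}h\Big\|^2\le20\,r\,\|h\|^2 .
\end{equation}
In particular $\Pi\psi=0$, and Proposition~\ref{prop:decay} gives $|\ip{\psi,\tau_x\psi}|\lesssim(1+|x|)^{2-d}$. The average $\bar\psi$ of $\tau_y\psi$ over the last $d-2$ coordinates of $y$ therefore satisfies $\|\bar\psi\|^2\lesssim M^{2-d}\log M$.

The vector corresponding to $\Phi^\eta$ is an average of translates of $\sum_{t,t'=1}^{M/2}\tau_{2te_1+2t'e_2}\bar\psi$. Two applications of \eqref{eq:type} bound its squared norm by $CM^{4-d}\log M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}(i)]
Assume \eqref{eq:hyp}. Proposition~\ref{prop:step} and Lemmas~\ref{lem:large} and~\ref{lem:small} give
\[
\|s_{k+1}(p)\|_2\le\big(CM^{2-d/2}(\log M)^{1/2}+C_M\eta\big)\,\eps_k .
\]
Choose $M$ large and then $\eta$ small, so that the bracket is at most $M^{-\kappa}$. For $\beta$ large enough that $\eps_0\le\eta^4$, the induction proceeds for all $k$.
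\end{proof}

\subsection{Dimension four}

Here $M=400$, so constants no longer need a subscript. We take $\delta$ small and then $\beta$ large, and set
\[
K=\lfloor\delta^2\beta^{1/4}\rfloor,\qquad L=M^{2K},\qquad\eps=\delta/K,\qquad t=\delta\eps .
\]
Then $t\ge\beta^{-1/4}$, $L\ge\beta$, and $\beta t^2/\log L\gtrsim\delta^{-4}\log L$. Let $Y$ be the restriction of $U+\xi$ to the planar box $B(0,2L)$.

\begin{lemma}[Concentration]\label{lem:conc}
If $\mathcal A$ is a gauge invariant set with $\P(Y\in\mathcal A)\ge\frac14$, then $\P(\dist(Y,\mathcal A)\ge t)\lesssim L^{-10}$, where $\dist$ is the Euclidean distance.
\end{lemma}

\begin{proof}
Let $f=1\wedge\dist(\cdot,\mathcal A)$. It suffices to show that $\P(|f(Y)-\E f(Y)|\ge t/2)\lesssim L^{-10}$. For $z\in\Z^2$, let $X_z$ be the value of $\bar f$ on the restriction of $U$ to the plane $\Z^2\times\{z\}$. Let $\bar X$ be the average of $X_z$ over $\{0,\dots,D-1\}^2$, where $D=L^{21}$. We estimate three differences.

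First, $f(Y)-X_0$ is sub-Gaussian with variance $O(1/\beta)$, by Gaussian concentration.

Second, averaging over nearly straight paths from $0$ gives a flow $J$ on the edges of $\Z^2$ with
\[
X_0-\bar X=\sum_{(z,z')}J(z,z')(X_z-X_{z'}),\qquad\sum J^2\lesssim\log D .
\]
Distinct planes share no edges. So the terms in direction $3$ have the form in Proposition~\ref{prop:GD}, with $\sum_t\Lip(F_t)^2\le\sum J^2$, and so do the terms in direction $4$. By Cauchy--Schwarz, $X_0-\bar X$ is sub-Gaussian with variance $O(\beta^{-1}\log L)$.

Third, Proposition~\ref{prop:decay} on $L\Z^4$ gives $|\operatorname{Cov}(X_0,X_{Lz})|\lesssim(1+|z|)^{-2}$. Splitting the average into cosets of $L\Z^2$, we get $\operatorname{Var}\bar X\lesssim L/D$.

The probability in question is therefore at most $C\exp(-c\beta t^2/\log L)+Ct^{-2}L^{-20}$, which is $O(L^{-10})$.
\end{proof}

Call an edge \emph{bad}, of level $-1$, if $\dist(U(e)+\xi(e),G)>\eps$. Call a plaquette of level $j\ge0$ bad if $s_j(p)>\eps$. Let $\cG_k$ be the event that $B(0,L)$ contains nothing bad of level at most $k$. It is a gauge invariant condition on $Y$.

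\begin{lemma}[Stability]\label{lem:stable}
Let $-1\le k<K$, and let $Y,\tilde Y\in\cG_k$ be at distance at most $t$. Along the segment joining them, and inside $B(0,L/2)$, we have $s_j\le2\eps$ for $j\le k$. Moreover, for $j\le k+1$, the field $V_j$ has speed $O(t)$ after a gauge transformation.
\end{lemma}

\begin{proof}
The field $V_0$ has speed $O(t)$ because $\pi$ is smooth near $G$. If $V_j$ has speed $O(t)$ and $j\le k$, then $s_j\le\eps+O(t)\le2\eps$ along the segment. Lemma~\ref{lem:speed} then bounds the speed of $V_{j+1}$, on a box smaller by $O(L_{j+1})$. The constants stay bounded, because $(1+C\eps)^K\le e^{C\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}(ii)]
Let $P$ be the plaquette of level $k+1$ at the origin. We prove by induction on $k<K$ that
\begin{equation}\label{eq:primary}
\P(\cG_k,\ P\text{ is bad})\le CL^{-10}.
\end{equation}
An edge is bad with probability at most $L^{-10}$. Suppose \eqref{eq:primary} holds below level $k$. If $\cG_k$ fails, we move from a bad object to one of lower level within distance $L$, for as long as this is possible. We end, inside $B(0,(K+3)L)$, at a bad edge or at a translate of one of the events in \eqref{eq:primary}. A union bound gives $\P(\cG_k^c)\le L^{-7}$. The theorem thus follows from \eqref{eq:primary}.

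We use the following consequence of Lemma~\ref{lem:conc}. Let $\Psi$ be a gauge invariant function that changes by at most $r$ between points of $\cG_k$ at distance at most $t$. Let $\mathsf m$ be a median of $\Psi$ given $\cG_k$. Applying the lemma to the sets $\cG_k\cap\{\pm(\Psi-\mathsf m)\le0\}$ gives
\begin{equation}\label{eq:median}
\P(\cG_k,\ |\Psi-\mathsf m|>r)\lesssim L^{-10}.
\end{equation}
By Lemma~\ref{lem:stable}, this applies to $\Psi=s_{k+1}(P)$ with $r=O(\delta\eps)$. It remains to show that the median of $s_{k+1}(P)$ is $O(\sqrt\delta\,\eps)$. For $k=-1$ this follows from Lemma~\ref{lem:initial}.

Let $k\ge0$, and use $L_k$ as the unit of length. Put $h(x)=F_{(x;e_1,e_2)}-F_{(x;-e_1,e_2)}$ for the field $V_k$. Since $M$ is even, Lemma~\ref{lem:block}(c) and \eqref{eq:odd} give
\[
s_{k+1}(P)\lesssim\sum_{|x|\le2M}|h(x)|+\eps^2\qquad\text{on }\cG_k .
\]
So it suffices to prove that $q:=\E|h(0)|^2\lesssim\delta\eps^2$.

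Choose $n=n(N)$ such that, among any $n$ non-zero $N\times N$ matrices, two make an angle at most $\pi/3$. For $1\le a\le n$, set
\[
x_a=20ae_1,\qquad h_a=\Ad_{V_k([0,x_a])}h(x_a).
\]
The inner products $\ip{h_a,h_b}$ are gauge invariant and bounded. By Lemma~\ref{lem:stable}, they satisfy \eqref{eq:median} with $r=O(\eps t)=O(\delta\eps^2)$. Hence, with positive probability, all of them are within $O(\delta\eps^2)$ of their means.

Let $a<b$, let $z$ be the midpoint of $x_a$ and $x_b$, and let $\theta$ be the reflection exchanging these two points. Then $h(x_b)\circ\theta=-h(x_a)$. Let $D$ be the holonomy from $z$ to $z+5e_1$ given by Lemma~\ref{lem:paths}(b), followed by $V_k([z+5e_1,x_b])$. Reflection positivity for $\Ad_Dh(x_b)$ gives
\[
\E\ip{h(x_a),\Ad_{(D\circ\theta)^{-1}D}h(x_b)}\le0 .
\]
On $\cG_k$ we have $|h|\lesssim\eps$, and Lemma~\ref{lem:paths}(a) shows that $(D\circ\theta)^{-1}D$ is within $O(K\eps)=O(\delta)$ of $V_k([x_a,x_b])$. Therefore $\E\ip{h_a,h_b}\le C\delta\eps^2$.

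Consequently there exist matrices $h_1,\dots,h_n$ with $|h_a|^2\ge q-C\delta\eps^2$ for all $a$, and $\ip{h_a,h_b}\le C\delta\eps^2$ for all $a\ne b$. By the choice of $n$, this forces $q\lesssim\delta\eps^2$.
\end{proof}

\subsection{Wilson loops}

It remains to pass from the averaged fields to the original one.

\begin{proposition}\label{prop:wilson}
In either setting, suppose that
\[
\|V_0(e)-U(e)\|_2+\sum_{j\le k}\|s_j(p)\|_2\le\Delta\le1/C_M .
\]
Then $W(R,R)\ge\exp(-C_M\Delta^2R)$ for all $1\le R\le L_k$.
\end{proposition}

\begin{proof}
We may take $k$ minimal with $R\le L_k$. Let $x=0$, $y=Re_2$ and $w=10L_ke_1$, and let $\theta$ be the reflection in $\{x_1=0\}$. Let $f$ be the holonomy from $x+e_1$ to $w$ and then back to $y+e_1$, along the paths of Lemma~\ref{lem:paths}(b) with $n=e_1$. Let $f_1$ be the average of $f$ over the auxiliary variables. It has operator norm at most $1$, and depends on $U$ in $\{x_1\ge1\}\cap B(0,C_MR)$. For integers $t\ge0$, let $f_t$ be its translate by $(t-1)e_1$, and put
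\[
h_t=U([x,x+te_1])\,f_t\,U([y+te_1,y]),\qquad g(t)=N^{-1}\E\ip{h_t\circ\theta,h_t}.
\]
Thus $g(t)$ is the expectation of a loop with two straight sides of length $2t$, closed by two averaged caps.

The two caps use disjoint auxiliary variables. So $g(1)=1-\frac1{2N}\E|\ell-1|^2$, where $\ell\in G$ is the holonomy of the loop before averaging. Apply Lemma~\ref{lem:paths}(a) at $x$ and at $y$, comparing the path to $w$ with its mirror image followed by $[\theta w,w]$. This gives $\|\ell-1\|_2\le C_M\Delta$, and hence $g(1)\ge1-C_M\Delta^2$.

By translation invariance, $g(t)=N^{-1}\E\ip{h_{t-1}\circ\theta,h_{t+1}}$. Reflection positivity then gives $g(t)^2\le g(t-1)g(t+1)$. As $g(0)\le1$, we obtain $g(t)\ge g(1)^t$.

We now remove the caps. The mirrors $\{x_1=x_2\}$ and $\{x_1+x_2=R\}$ divide space into four quadrants. Take $t=\lceil C_MR\rceil$ so large that the caps lie in the left and right quadrants. The loop is then a product of four matrices of operator norm at most $1$, one in each quadrant. The factor in the bottom quadrant is $U([0,Re_1])$.

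Apply the Cauchy--Schwarz inequality for the first mirror, keeping the side that contains $[0,Re_1]$ and bounding the other factor by $1$. This bounds $g(t)^2$ by a loop that contains the path from $Re_2$ through $0$ to $Re_1$, and whose remainder lies in $\{x_1+x_2\ge R\}$. Doing the same for the second mirror turns this path into the full square. Hence $W(R,R)\ge g(t)^4\ge g(1)^{4t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reflection positivity for axis mirrors and half-mirrors shows, as in \cite{Sei78}, that $W$ is non-negative and log-convex in each variable, with $W(R,0)=1$. Thus
\begin{equation}\label{eq:convex}
W(R,T)\ge W(R,T')^{T/T'}\qquad\text{for }T\ge T'\ge1,
\end{equation}
and likewise in $R$. By symmetry we may suppose that $R\le T$.

If $d\ge5$, Theorem~\ref{thm:flat}(i) with $\kappa=\frac14$ allows us to take $\Delta=C\beta^{-1/2}$ in Proposition~\ref{prop:wilson}, for every $k$. Part (i) follows from \eqref{eq:convex} with $T'=R$.

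If $d=4$, we have $|V_0(e)-U(e)|\le2|\xi(e)|$. Theorem~\ref{thm:flat}(ii) then allows us to take $k=K$ and $\Delta=O(\delta)$. For small $\delta$ this gives $W(R,R)\ge e^{-R}$, and hence $W(R,T)\ge e^{-T}$, whenever $R\le L_K$. For $R>L_K$ we get $W(R,T)\ge W(L_K,T)^{R/L_K}\ge e^{-RT/L_K}$. Since $L_K\ge e^{c\beta^{1/4}}$, part (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
For $|x|\le L_k$, let $g(x)$ be the holonomy from $x$ to $10L_ke_1$ given by Lemma~\ref{lem:paths}(b). Put $\tilde U_k(x,x')=g(x)^{-1}U(x,x')g(x')$. Lemma~\ref{lem:paths}(a) and Theorem~\ref{thm:flat}(i) give $\|\tilde U_k(e)-1\|_2\lesssim\beta^{-1/2}$, uniformly in $k$ and $e$. Translate $\tilde U_k$ by an independent uniform point of $B(0,L_k/2)$, and let $\tilde U$ be a limit point in law as $k\to\infty$. It is translation invariant and satisfies the same bound. An independent Haar gauge transformation sends each $\tilde U_k$ to a field with the local law of $\mu$, and this property passes to the limit.
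\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
$W(R,T)$ & Wilson loop expectation & 1\\
$s(\gamma)$, $Q$, $\pi$ & Size of a holonomy, plaquette weight, projection onto $G$ & 2.1\\
$n$, $n^\vee$, $\theta$ & Root, coroot, reflection & 2.2\\
$\xi$, $\bar F$ & Gaussian noise, average of $F$ over the noise & 3.3\\
$\cR$, $u_a$ & Block average, frame & 4.1\\
$F_\alpha$, $\Phi^\eta$ & Linearised curvature, its truncated block sum & 4.1\\
$\Lambda_\varrho$ & Large field functional & 4.2\\
$V_j$, $L_j$, $s_j$, $\sigma_j$ & Field, spacing and curvature at level $j$ & 4.4\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
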